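\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\B{{\mathbb B}}
\def\OO{{\mathcal O}}
\def\MM{{\mathcal M}}
\def\Re{{\rm Re}\,}
\def\Aut{{\rm Aut}}
\def\Frac{{\rm Frac}\,}

\begin{document}

\title[Domains with noncompact automorphism group]{Pseudoconvex domains of finite type in $\C^n$\\ with noncompact automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 32M05. Secondary: 32T25, 32V40, 32A25}

\begin{abstract}
We prove the conjecture of Bedford and Pinchuk in every dimension. Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite type. Then its automorphism group is noncompact if and only if $\Omega$ is biholomorphic to a polynomial ellipsoid $\{|w|^2+P(z,\bar z)<1\}$. We make no assumption of convexity, on the rank of the Levi form, or on the way orbits approach the boundary. In the course of the proof, we show that a defining function, rescaled by a divergent sequence of automorphisms, subconverges to a Hermitian form of finite rank. This yields a one-parameter group of automorphisms, which we normalize at its fixed point by transporting a reflection identity along a Segre chain.
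\end{abstract}

\maketitle

\begin{center}
\begin{minipage}[t]{10cm}
{\scriptsize
\centerline{\bf Table of contents}
\smallskip
{\bf \S1.~Introduction}

{\bf \S2.~Preliminaries}

{\bf \S3.~Proof of Theorem~1.1}

{\bf \S4.~Boundary behaviour of the flow}

{\bf \S5.~Reflection identity and Segre chains}

{\bf \S6.~Normal form at the fixed point}
}
\end{minipage}
\end{center}

\section{Introduction}

Fix positive integers $m_1,\dots,m_{n-1}$, and for a multi-index $\alpha$ set ${\rm wt}\,\alpha=\sum\alpha_k/m_k$. We call a real polynomial on $\C^{n-1}$ of the form
\[
P(z)=\sum_{{\rm wt}\,\alpha\,=\,{\rm wt}\,\beta\,=\,1}a_{\alpha\beta}\,z^\alpha\bar z^\beta
\]
{\it admissible} if it is plurisubharmonic and positive outside the origin. The corresponding {\it polynomial ellipsoid} is
\[
E_P=\{(w,z)\in\C\times\C^{n-1}:\ |w|^2+P(z)<1\}.
\]
It is bounded and pseudoconvex, with smooth real algebraic boundary. For instance, $P=\sum|z_k|^2$ gives the ball. The group $\Aut(E_P)$ is noncompact, since for $|a|<1$ it contains the map
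\begin{equation}\label{mob}
w\mapsto\frac{w-a}{1-\bar aw},\qquad z_k\mapsto z_k\Big(\frac{\sqrt{1-|a|^2}}{1-\bar aw}\Big)^{1/m_k}.
\end{equation}
Bedford and Pinchuk conjectured that these are the only smoothly bounded pseudoconvex domains of finite type with noncompact automorphism group ({\it see} [BP1991] and the survey [IK1999]). This article is devoted to their conjecture.

\subsection{Short history of the problem}
In the strongly pseudoconvex case only the ball occurs, by Wong [Wo1977] and Rosay [Ro1979]. Bedford and Pinchuk proved the conjecture for real analytic boundaries in $\C^2$ [BP1988], where they later removed pseudoconvexity [BP1998]. They also proved it when the Levi form has corank at most one [BP1991] and for convex domains [BP1994]. Related local results are due to Berteloot [Bt1994] in $\C^2$ and to Gaussier [Ga1997] in the convex case. These proofs use the scaling method, whose convergence rests on geometric information that is not available at a general point of finite type. For general domains of finite type, Zimmer [Zi2020] described the group $\Aut(\Omega)$ under the assumption that an orbit has at least two boundary accumulation points. To our knowledge, the conjecture has remained open for $n\geq3$, even for real analytic boundaries.

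\subsection{The main results}

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$, $n\geq2$, be a bounded pseudoconvex domain with $\mathcal C^\infty$ boundary of finite type. Then $\Aut(\Omega)$ is noncompact if and only if $\Omega$ is biholomorphic to a polynomial ellipsoid $E_P$.
\end{theorem}

Compact real analytic boundaries are of finite type [DF1978], [DA1982], and biholomorphisms between bounded pseudoconvex domains with such boundaries extend holomorphically past the closures [DF1988]. Hence:

\begin{corollary}
A bounded pseudoconvex domain with real analytic boundary and noncompact automorphism group is equivalent to some $E_P$ by a map which is biholomorphic near its closure. In particular, the automorphism group is compact as soon as the boundary is not locally algebraizable at some point.
\end{corollary}

In general, the equivalence of Theorem~\ref{main} is a diffeomorphism of the closures [BL1980]. By \eqref{mob}, we get:

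\begin{corollary}
For $\Omega$ as in Theorem~\ref{main}, either $\Aut(\Omega)$ is compact, or $\Omega$ is contractible and has an orbit accumulating on a whole circle of $\partial\Omega$. Thus the assumption of {\rm [Zi2020]} holds whenever $\Aut(\Omega)$ is noncompact.
\end{corollary}

We say nothing about domains of infinite type, nor about domains which are not pseudoconvex.

\subsection{Method and contents}
Like Bedford and Pinchuk, we first produce a one-parameter group and then study it at its fixed point $p$. For the first step we apply the transformation rule of the Bergman kernel to a divergent sequence of automorphisms, as Bell did in [Be1988]. The new point is that this rule confines the rescaled defining functions to a space of finite dimension, up to a negligible error.

The second step has a parallel in the work of Gaussier and Merker [GM2004]. They observed that the coordinates which straighten an infinitesimal CR automorphism of an algebraic manifold, although transcendental, have algebraic derivatives. They obtained this by substituting reflection identities along Segre chains. Here, the coordinates which straighten our vector field are singular at $p$, but they satisfy a linear differential system with formal meromorphic coefficients. Substitution along a Segre chain shows that its solutions are formal meromorphic as well. Continuation along Segre varieties goes back to Webster [We1977], and our chain of length two is a formal version of an argument of Shafikov [Sh2000].

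In \S2 we collect the tools and state the technical Theorem~\ref{tech}. We deduce Theorem~\ref{main} from it in \S3, and we prove it in \S\S4--6.

\section{Preliminaries}

Throughout, $\Omega$ is as in Theorem~\ref{main} and $M=\partial\Omega$. Finite type is meant in the sense of [DA1982]. It implies that $M$ contains no nonconstant holomorphic curve, not even a formal one. Estimates are uniform when the point ranges over a compact set. The exponents $N,c>0$ may change from line to line, but they do not depend on this set. We write $O(t^{-\infty})$ for a quantity which is $O(t^{-N})$ for all $N$ as $t\to+\infty$.

\subsection{Three known facts}

\noindent{\bf (F1)} [DF1977]. There are a smooth defining function $\rho$ and $\eta>0$ such that $-(-\rho)^\eta$ is plurisubharmonic on $\Omega$. We set $\delta=-\rho$. By the maximum principle and finite type, a locally uniform limit of holomorphic maps from a connected manifold into $\Omega$ either takes its values in $\Omega$ or is a constant in $M$.

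\smallskip\noindent{\bf (F2)} [Ch1992]. For some $\varepsilon>0$, the Kobayashi length of a vector $v$ at $Z\in\Omega$ is $\gtrsim|v|\,\delta(Z)^{-\varepsilon}$. It is also trivially $\lesssim|v|/\delta(Z)$. Hence, uniformly in $\varphi\in\Aut(\Omega)$,
\begin{equation}\label{kob}
\delta(\varphi(Z))\,|v|\lesssim|d\varphi(Z)v|\lesssim\delta(\varphi(Z))^\varepsilon\,|v|.
\end{equation}

\noindent{\bf (F3)} [Ca1987]. The Bergman projection $\Pi$ maps $\mathcal C^\infty(\overline\Omega)$ into itself. It is continuous there, by the closed graph theorem.

\smallskip
Let $K$ be the Bergman kernel. Let $\mathcal S$ be the linear span of the functions $K(\cdot,W)$, $W\in\Omega$, and put $K_\beta(Z,y)=\partial_{\bar y}^\beta K(Z,y)$. The next lemma is essentially contained in [BL1980].

\begin{lemma}\label{berg}
The kernel $K$ is smooth on $\overline\Omega\times\Omega$ and on $\Omega\times\overline\Omega$. For $y\in\overline\Omega$, each $K_\beta(Z,y)$ is bounded on $\Omega$ by a constant times a negative power of $\delta(Z)$. Every holomorphic jet at $y$ is the jet of an element of $\mathcal S$. Consequently the functions $K_\beta(\cdot,y)$ are linearly independent.
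\end{lemma}

\proof
We have $K(\cdot,W)=\Pi\chi_W$, where $\chi_W$ is a radial bump function of mass one centered at $W$, of radius comparable to $\delta(W)$. This gives the first two assertions. By Bell's lemma [BL1980], [Be1981], a holomorphic polynomial $g$ equals $\Pi u$ for some $u\in\mathcal C^\infty(\overline\Omega)$ vanishing on $M$ to any prescribed order. Approximating $u$ by functions of compact support, and then the integral by Riemann sums, we see that $g$ is a limit of elements of $\mathcal S$ in any given $\mathcal C^\ell(\overline\Omega)$ norm. So the space of $\ell$-jets of $\mathcal S$ at $y$ is dense, hence full.
\endproof

\subsection{Formal complexification}\label{formal}
Let $p\in M$ be the origin. Write $Z=(Z_0,Z')$, and let the independent variable $\zeta=(\zeta_0,\zeta')$ stand for $\bar Z$. Put $\OO=\C[[Z]]$ and $\overline\OO=\C[[\zeta]]$, with fraction fields $\F$ and $\overline\F$. We also write $\rho(Z,\zeta)$ for the Taylor series of $\rho$. We choose formal coordinates in which $\rho(Z,0)$ is $Z_0$ times a unit. The complexification $\MM=\{\rho=0\}$ is then a graph $Z_0=Q(Z',\zeta)$, and its ring is
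\[
\OO_\MM=\C[[Z,\zeta]]/(\rho)=\C[[Z,\zeta']]=\C[[Z',\zeta]].
\]
Since $M$ does not contain the formal hypersurface $\{Z_0=0\}$,
\begin{equation}\label{min}
Q(Z',(0,\zeta'))\neq0,\qquad\text{whereas}\quad Q(Z',0)=0.
\end{equation}

\begin{lemma}\label{primes}
Prime elements of $\OO$ and of $\overline\OO$ remain prime in $\OO_\MM$. There, no prime of $\OO$ is associated to a prime of $\overline\OO$.
\end{lemma}

\proof
The first assertion is clear. Suppose that $\pi(Z)$ is a unit multiple of $\pi'(\zeta)$ on $\MM$. Setting $\zeta=0$, we see that $Z_0$ divides $\pi$. Likewise $\zeta_0$ divides $\pi'$. So $Z_0$ and $\zeta_0$ are associated, contrary to \eqref{min}.
\endproof

An {\it arc} is a tuple of series in $\C[[\lambda]]$ without constant terms. We use the standard {\it curve selection lemma}: if no power of $g\in\C[[x]]$ lies in an ideal $I$, then some arc annihilates $I$ but not $g$.

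\subsection{Translation structures}

\begin{definition}\label{def}
{\rm A {\it translation structure} on $\Omega$ consists of a function $R<0$, a holomorphic vector field $Y$ and a zero-free holomorphic function $\kappa$, such that:
\begin{itemize}
\item[{\bf (T1)}] $|\kappa|^2R$ is a Hermitian form in finitely many holomorphic functions, each of which is $O(\delta^{-N})$ on $\Omega$;
\item[{\bf (T2)}] $YR=1$, and the complex flow $\Phi(Z,\tau)\in\Omega$ of $Y$ is defined whenever $R(Z)+2\,\Re\tau<0$;
\item[{\bf (T3)}] this flow preserves the form $\kappa\,dZ_0\wedge\dots\wedge dZ_{n-1}$.
\end{itemize}}
\end{definition}

By (T2), the maps $T_t=\Phi(\cdot,it)$, $t$ real, form a one-parameter group of automorphisms. The following theorem is proved in \S\S4--6.

\begin{theorem}\label{tech}
Given a translation structure on $\Omega$, the field $Y$ is smooth on $\overline\Omega$, and there is a point $p\in M$ with the following properties.
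\begin{itemize}
\item[{\bf (1)}] On compact subsets of $\Omega$, we have $|T_t(Z)-p|\lesssim t^{-c}$ as $t\to+\infty$.
\item[{\bf (2)}] There are an admissible $P$ and formal holomorphic coordinates at $p$ in which $\rho$ is the product of $Z_0+\bar Z_0+P(Z')$ by a series with positive constant term, and in which the Taylor series of $Y$ is
\[
Y_0=-Z_0\Big(Z_0\,\partial_{Z_0}+\sum_{k\geq1}\frac{Z_k}{m_k}\,\partial_{Z_k}\Big).
\]
\end{itemize}
\end{theorem}

\section{Proof of Theorem~1.1}

In view of \eqref{mob}, we may assume that $\Aut(\Omega)$ is noncompact. We first construct a translation structure. Then, admitting Theorem~\ref{tech}, we turn the formal normal form into a global equivalence.

\subsection{First step: construction of a translation structure}
By H.~Cartan's theorem, $\Aut(\Omega)$ acts properly on $\Omega$. By (F1), there are thus $\varphi_\nu\in\Aut(\Omega)$ and $x,y\in M$ such that $\varphi_\nu\to x$ and $\psi_\nu:=\varphi_\nu^{-1}\to y$ locally uniformly. Let $J_\nu$ and $J_\nu'$ be the Jacobian determinants of $\varphi_\nu$ and $\psi_\nu$.

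\begin{proposition}\label{scale}
The function $\kappa=K(\cdot,y)$ is zero-free. After extraction, there are constants $c_\nu\neq0$ and positive $\delta_\nu\to0$ such that
\[
J_\nu/c_\nu\to\kappa,\qquad(\rho\circ\varphi_\nu)/\delta_\nu\to R
\]
locally uniformly on $\Omega$, where $R$ is negative and satisfies {\rm (T1)}.
\end{proposition}

\proof
The transformation rule reads
\begin{equation}\label{rule}
K(\varphi_\nu(Z),W)\,J_\nu(Z)=K(Z,\psi_\nu(W))\,\overline{J'_\nu(W)}.
\end{equation}
By Lemma~\ref{berg}, neither $K(\cdot,y)$ nor $K(x,\cdot)$ vanishes identically. Choose $W_0$ with $K(x,W_0)\neq0$ and put $c_\nu=\overline{J'_\nu(W_0)}/K(x,W_0)$. Then $J_\nu/c_\nu\to\kappa$, and $\kappa$ is zero-free by Hurwitz's theorem. Symmetrically, $\overline{J'_\nu}/c_\nu$ tends to the zero-free function $K(x,\cdot)$. So $|J_\nu|$ and $|J_\nu'|$ are comparable to $j_\nu:=|c_\nu|$ on compact sets. By \eqref{kob}, we get $j_\nu\to0$ and
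\begin{equation}\label{size}
j_\nu^{1/(n\varepsilon)}\lesssim\delta\circ\varphi_\nu\lesssim j_\nu^{1/n},\qquad|d\varphi_\nu|+|d\psi_\nu|\lesssim d_\nu:=j_\nu^{\varepsilon/n}.
\end{equation}
Fix $Z^0\in\Omega$ and put $x_\nu=\varphi_\nu(Z^0)$, $y_\nu=\psi_\nu(Z^0)$. Fix also $\ell$ so large that
\begin{equation}\label{ell}
d_\nu^{\ell+1}=o\big(j_\nu^{2+1/(n\varepsilon)}\big).
\end{equation}

Choose $g_1,\dots,g_q\in\mathcal S$ whose $\ell$-jets at $x$ form a basis of the holomorphic $\ell$-jets. The same then holds at $x_\nu$, uniformly for large $\nu$. Taylor's formula for $\rho$ at $x_\nu$ therefore gives bounded Hermitian matrices $b^\nu$ with
\[
\rho(Z)=\sum b^\nu_{ik}\,g_i(Z)\overline{g_k(Z)}+O(|Z-x_\nu|^{\ell+1})\quad\text{on }\overline\Omega.
\]
By \eqref{rule}, the function $(g_i\circ\varphi_\nu)J_\nu$ is a combination, with bounded coefficients, of finitely many functions $K(\cdot,\psi_\nu(W))$, the points $W$ being fixed. We expand these in the second variable at $y_\nu$. By \eqref{size}, on compact sets, $(g_i\circ\varphi_\nu)J_\nu$ differs by $O(d_\nu^{\ell+1})$ from a combination of the $K_\beta(\cdot,y_\nu)$, $|\beta|\leq\ell$. Hence there are Hermitian matrices $a^\nu$ such that
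\[
(\rho\circ\varphi_\nu)\,|J_\nu|^2=\sum_{|\beta|,|\gamma|\leq\ell}a^\nu_{\beta\gamma}\,K_\beta(\cdot,y_\nu)\,\overline{K_\gamma(\cdot,y_\nu)}+O(d_\nu^{\ell+1}).
\]
Evaluating at $Z^0$ and using \eqref{size} and \eqref{ell}, we see that the error is $o(\|a^\nu\|)$. After extraction, $a^\nu/\|a^\nu\|$ tends to a matrix $a\neq0$. With $\delta_\nu=\|a^\nu\|/j_\nu^2$, we obtain
\[
\frac{\rho\circ\varphi_\nu}{\delta_\nu}\longrightarrow R:=|\kappa|^{-2}\sum a_{\beta\gamma}\,K_\beta(\cdot,y)\,\overline{K_\gamma(\cdot,y)}.
\]
Lemma~\ref{berg} gives (T1) and $R\not\equiv0$. In particular $\delta_\nu\to0$. By (F1), the function $-(-R)^\eta\leq0$ is plurisubharmonic, so $R<0$ everywhere.
\endproof

Now choose $e\in\C^n$ with $\sum_ke_k\,\partial_{Z_k}\rho(x)=1$. Then
\[
\rho(\varphi_\nu(Z)+\tau\delta_\nu e)/\delta_\nu\longrightarrow R(Z)+2\,\Re\tau .
\]
On every compact subset of the connected set $\mathcal D=\{R(Z)+2\,\Re\tau<0\}$, the maps
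\[
\Phi_\nu(Z,\tau)=\psi_\nu\big(\varphi_\nu(Z)+\tau\delta_\nu e\big)\in\Omega
\]
are thus defined for large $\nu$. After extraction they converge to a holomorphic map $\Phi$ with $\Phi(Z,0)=Z$. By (F1), $\Phi(\mathcal D)\subset\Omega$. The maps $\Phi_\nu$ satisfy the flow identity and preserve $J_\nu\,dZ_0\wedge\dots\wedge dZ_{n-1}$. In the limit, $\Phi$ is the flow of a holomorphic vector field $Y$, it satisfies (T3), and $R(\Phi(Z,\tau))=R(Z)+2\,\Re\tau$. The last identity gives $YR=1$. So $(R,Y,\kappa)$ is a translation structure.

\subsection{Second step: the global equivalence}
Let $p$, $P$ and $c$ be given by Theorem~\ref{tech}. Put $m=2\max m_k$ and fix $N$ with $c(N-2m)>1$. Truncating the formal coordinates, we get holomorphic coordinates on a small neighborhood $U$ of $p$ in which
\[
Y=Y_0+O(|Z|^N),\qquad\Omega\cap U=\{2\,\Re Z_0+P(Z')+O(|Z|^N)<0\}.
\]
Since $P(Z')\gtrsim|Z'|^m$, on $\Omega\cap U$ we have $|Z|^m\lesssim|Z_0|$ and $Z_0\notin[0,\infty)$. The map
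\[
(w,z)=\Psi(Z):=\big(1/Z_0,\ (Z_k(-Z_0)^{-1/m_k})_{k\geq1}\big)
\]
is holomorphic and injective off $\{Z_0\in[0,\infty)\}$, and it sends $Y_0$ to $\partial_w$. As $|d\Psi|\lesssim|Z_0|^{-2}$, we get $Y\Psi=(1,0)+O(|Z|^{N-2m})$ on $\Omega\cap U$. The maps $\Psi_t=\Psi\circ T_t-(it,0)$ are defined on any compact subset of $\Omega$ for large $t$, and
\[
\partial_t\Psi_t=O(t^{-c(N-2m)}).
\]
So they converge to a holomorphic map $\Psi_\infty:\Omega\to\C^n$ with $Y\Psi_\infty=(1,0)$.

Put $r=2\,\Re w+P(z)$ and $\Omega_0=\{r<0\}$. If $(w,z)$ is bounded and $Z=\Psi^{-1}(w+it,z)$, then $|Z_0|\sim1/t$ and $|Z|\lesssim t^{-2/m}$. Therefore
\[
\big(2\,\Re Z_0+P(Z')+O(|Z|^N)\big)/|Z_0|^2=r(w,z)+o(1).
\]
This has two consequences. First, $r\circ\Psi_\infty\leq0$. This function is plurisubharmonic and nonconstant, so $\Psi_\infty(\Omega)\subset\Omega_0$. Second, the inverses $\Psi_t^{-1}$ are defined on any compact subset of $\Omega_0$ for large $t$, with values in $\Omega$. Let $\Theta$ be one of their limits. Then $\Theta\circ\Psi_\infty={\rm Id}$, so $\Theta(\Omega_0)\subset\Omega$ by (F1), and then $\Psi_\infty\circ\Theta={\rm Id}$. Thus $\Omega$ is biholomorphic to $\Omega_0$. Finally, the Cayley map
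\[
w\mapsto\frac{1+w}{1-w},\qquad z_k\mapsto z_k\Big(\frac{\sqrt2}{1-w}\Big)^{1/m_k}
\]
sends $\Omega_0$ onto $E_P$. It remains to prove Theorem~\ref{tech}. \qed

\section{Boundary behaviour of the flow}

From now on a translation structure is fixed.

\begin{lemma}\label{smooth}
The field $Y$ is smooth on $\overline\Omega$. The function $h=Y\rho|_M$ is real and nonnegative, and $M_1=\{h>0\}$ is dense in $M$. Near each point of $M_1$, the function $R$ is smooth up to $M$ and vanishes on $M$.
\end{lemma}

\proof
Differentiating the transformation rule for $T_t$ at $t=0$ gives
\[
(Y+{\rm div}\,Y)_Z\,K(Z,W)=\overline{(Y+{\rm div}\,Y)}_W\,K(Z,W).
\]
So $Yg+g\,{\rm div}\,Y$ is smooth on $\overline\Omega$ for all $g\in\mathcal S$. At a given boundary point, choose $g,g_0,\dots,g_{n-1}\in\mathcal S$ with the $1$-jets of $1,Z_0,\dots,Z_{n-1}$. Near this point the functions $Y(g_k/g)$ are smooth, hence so is $Y$.

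Extend $Y$ smoothly to $\C^n$, with compact support. Then $T_t$ extends as the flow of $i(Y-\bar Y)$. It preserves $M$, so $h$ is real. The flow $\sigma_s$ of $Y+\bar Y$ maps $\Omega$ into $\Omega$ for $s\leq0$, so $h\geq0$. Suppose that $h$ vanishes on an open subset of $M$. By boundary uniqueness, $Y\neq0$ at some point of this subset. The two commuting real fields are tangent to $M$ there, and they integrate to a complex curve in $M$. This is impossible.

Near a point of $M_1$, the field $Y+\bar Y$ is transversal to $M$. The time at which $\sigma_s(Z)$ leaves $\Omega$ is then smooth up to $M$ and vanishes on $M$. By (T2) and $R<0$, this time equals $-R(Z)/2$.
\endproof

\begin{lemma}\label{rate}
There is a point $p\in M$ such that, as $t\to+\infty$,
\[
|T_t(Z)-p|\lesssim t^{-c},\qquad\|dT_t(Z)^{-1}\|\lesssim t^N
\]
on compact subsets of $\Omega\cup M_1$. Moreover $h\circ T_t\gtrsim t^{-N}$ on compact subsets of $M_1$.
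\end{lemma}

\proof
Let $Z$ range first over a compact subset of $\Omega$, and let $\Re\tau\leq0$. Polarize $R$ and freeze the antiholomorphic variable. This gives a holomorphic function $g$ with $Yg=1$ and $\kappa g=O(\delta^{-N})$. The maps $\Phi(\cdot,\tau):\Omega\to\Omega$ have locally bounded Jacobians, so $|\kappa(\Phi(Z,\tau))|\gtrsim1$ by (T3). Since $g(\Phi(Z,\tau))=g(Z)+\tau$, it follows that
\[
\delta(\Phi(Z,\tau))\lesssim(1+|\tau|)^{-c}.
\]
The map $\Phi(Z,\cdot)$ is defined on a disc centered at $\tau$ of radius $\gtrsim1+|\Re\tau|$. By (F2),
\[
|Y(\Phi(Z,\tau))|\lesssim(1+|\tau|)^{-c}\,(1+|\Re\tau|)^{-1}.
\]
We integrate along $\tau=it-s$, $s\geq0$. For $t=0$, we find that $\Phi(\cdot,-s)$ converges as $s\to\infty$. By (F1) the limit is a constant $p\in M$, and clearly $Y(p)=0$. For general $t$, we find $|T_t(Z)-p|\lesssim t^{-c}$.

The function $\delta(\Phi(Z,\cdot))^\eta$ is positive and superharmonic on the half-plane $\{2\,\Re\tau<-R(Z)\}$. Comparison with the Green function with pole at $0$ gives $\delta(T_t(Z))\gtrsim t^{-2/\eta}$. The bound on $dT_t^{-1}$ now follows from \eqref{kob}.

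These estimates extend to compact subsets of $\Omega\cup M_1$. Indeed, $\sigma_{-1}$ maps such a set into $\Omega$, we have $T_t=\sigma_1\circ T_t\circ\sigma_{-1}$ on $\overline\Omega$, and $\sigma_1$ is a diffeomorphism fixing $p$. Finally, along $M$ we have $T_t^*d\rho=\mu_t\,d\rho$ with $\mu_t\gtrsim\|dT_t^{-1}\|^{-1}$. As $T_t$ preserves $Y$, we get $h\circ T_t=\mu_th$.
\endproof

This proves Theorem~\ref{tech}\,(1). We now use the notation of \S\ref{formal} at $p$, and we write $Y$ and $h$ also for the Taylor series. Lemmas~\ref{smooth} and~\ref{rate} show that
\begin{equation}\label{hh}
h=Y\rho=\bar Y\rho\neq0\quad\text{in }\OO_\MM,
\end{equation}
where $Y$ acts on $Z$ and $\bar Y$ acts on $\zeta$.

\section{Reflection identity and Segre chains}

\subsection{The formal counterpart of $R$}
Let $\B$ be the completion of the local ring of $\C[[Z,\zeta]]$ at the prime $(\rho)$. It contains $\F$ and $\overline\F$, its residue field is $\Frac\OO_\MM$, and the derivations $\partial_Z$, $\partial_\zeta$ extend to it. An element of $\B$ vanishes if all its derivatives, including itself, lie in $\rho\B$.

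An element $g\in\B$ killed by all the $\partial_{\zeta_k}$ lies in $\F$. Indeed, its residue in $\Frac\C[[Z,\zeta']]$ does not depend on $\zeta'$, so it is some $g_0\in\F$. Then $g-g_0\in\rho\B$ is killed by $\partial_{\zeta_0}$, and it vanishes because $\partial_{\zeta_0}\rho$ is a unit.

By \eqref{hh}, there is a unique $\widehat R\in\rho\B$ with $Y\widehat R=1$, namely
\begin{equation}\label{Rhat}
\widehat R=\sum_{i\geq1}r_i\,\rho^i,\qquad r_1=\frac1{Y\rho},\qquad r_{i+1}=-\frac{Yr_i}{(i+1)\,Y\rho}.
\end{equation}
By Lemma~\ref{smooth}, the same formulas give the Taylor expansion of $R$ along $M_1$.

Consider a polynomial in the derivatives of $R$ and of the coefficients of $Y$ and $\bar Y$, and suppose that it vanishes on $\Omega$. Then it also vanishes in $\B$ when $R$ is replaced by $\widehat R$. Indeed, by \eqref{Rhat}, each of its derivatives is given on $M_1$ by a universal expression $g/h^k$ with $g$ smooth on $M$. As $M_1$ is dense, $g\equiv0$ on $M$, so $g$ has Taylor series zero in $\OO_\MM$.

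We apply this twice. First, $\bar Y\widehat R=1$, so $\widehat R$ is Hermitian by uniqueness. Second, by (T1), the infinite matrix
\begin{equation}\label{matrix}
\big(\partial_Z^\alpha\partial_\zeta^\beta\widehat R\big)_{\alpha,\beta}
\end{equation}
has finite rank.

\begin{proposition}\label{mero}
There are $w,f_1,\dots,f_d\in\F$ and signs $\epsilon_i=\pm1$ such that $1,f_1,\dots,f_d$ are linearly independent over $\C$ and
\begin{equation}\label{herm}
\widehat R=w+\bar w+\sum_i\epsilon_if_i\bar f_i,\qquad Yw=1,\qquad Yf_i=0.
\end{equation}
The least common denominator $D\in\OO$ of $w,f_1,\dots,f_d$ divides a power of $h$ in $\OO_\MM$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The reflection identity}
Let $r$ be the rank of \eqref{matrix} modulo $\rho$. The derivatives of a minor of size $r+1$ are sums of such minors, so these minors vanish in $\B$. Choose a submatrix $S\in{\rm GL}_r(\B)$. By Cramer's rule, each row of \eqref{matrix} is a unique $\B$-linear combination of the $r$ rows of \eqref{matrix} which meet $S$. Differentiating such a relation with respect to $\zeta_k$ and using uniqueness, we see that its coefficients do not depend on $\zeta$. So they lie in $\F$. The same holds for the columns, with $\overline\F$. Therefore
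\begin{equation}\label{refl}
dS=\Lambda S+S\Lambda',
\end{equation}
where $\Lambda=\sum\Lambda_k\,dZ_k$ and $\Lambda'=\sum\Lambda'_k\,d\zeta_k$ have coefficient matrices over $\F$ and $\overline\F$ respectively. Since $S$ is invertible, the systems $dU=\Lambda U$ and $dV=V\Lambda'$ are integrable. Moreover, $\widehat R$ is a sum of entries of $S$ multiplied by elements of $\F$ and of $\overline\F$.

We call the restriction of \eqref{refl} to $\MM$ the {\it reflection identity}. The matrix $S$ remains invertible over $\Frac\OO_\MM$.

\subsection{Substitution along a Segre chain}

\begin{lemma}\label{chain}
The system $dU=\Lambda U$ has a solution in ${\rm GL}_r(\F)$. Likewise, $dV=V\Lambda'$ has a solution in ${\rm GL}_r(\overline\F)$.
\end{lemma}

\proof
By symmetry we treat only the first system. Let $\xi,\xi'$ be two $(n-1)$-tuples of new variables, and let $L=\Frac\C[[\xi,\xi']]$. Consider the point $q=(0,\xi)$ of the $\zeta$-space and the point $q'=(Q(\xi',q),\xi')$ of the $Z$-space. Both $(0,q)$ and $(q',q)$ lie on $\MM$, so $0,q,q'$ is a Segre chain. Taylor expansion at these points embeds our rings into rings of power series over $L$. Below, all derivations are $L$-linear.

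By \eqref{min}, the map $(\xi,\xi')\mapsto q'$ has generic rank $n$, so no nonzero element of $\OO$ vanishes at $q'$. Hence $\Lambda$ is regular at $q'$. By the formal Frobenius theorem, $dU=\Lambda U$ has a solution $U_1\in{\rm GL}_r(L[[Z-q']])$.

We expand on $\MM$ at $(q',q)$, in the coordinates $(Z'-\xi',\zeta-q)$. By the reflection identity, $V_1:=U_1^{-1}S$ satisfies $dV_1=V_1\Lambda'$. In particular it does not depend on $Z'$, so $V_1\in{\rm GL}_r(\Frac L[[\zeta-q]])$.

Next we expand on $\MM$ at $(0,q)$, in the coordinates $(Z,\zeta'-\xi)$. The matrix $U_2:=SV_1^{-1}$ satisfies $dU_2=\Lambda U_2$. It does not depend on $\zeta'$, so $U_2\in{\rm GL}_r(\Frac L[[Z]])$.

It remains to descend from $L$ to $\C$. Let $\Delta\in\OO$ be a common denominator of the $\Lambda_k$. The matrix $U_2$ has no pole along a prime $\pi\nmid\Delta$ of $L[[Z]]$, because some $\partial_{Z_k}$ would raise the order of this pole. So $\Delta^kU_2$ has entries in $L[[Z]]$ for some $k$. Let $\theta:L\to\C$ be a $\C$-linear form, acting on series coefficientwise. It is $\OO$-linear and commutes with $d$, so $\Delta^{-k}\theta(\Delta^kU_2)$ is a solution over $\F$. As $\theta$ varies, the columns of these solutions span $\F^r$. Otherwise a nonzero row vector over $\OO$ would annihilate all of them, and hence would annihilate $U_2$.
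\endproof

\subsection{End of the proof of Proposition~\ref{mero}}
Let $U$ and $V$ be given by Lemma~\ref{chain}. By \eqref{refl}, the matrix $U^{-1}SV^{-1}$ is constant. Hence $\widehat R$ is a Hermitian element of $\F\otimes_\C\overline\F$. Let $\mathcal V\subset\F$ be the smallest subspace with $\widehat R\in\mathcal V\otimes\overline{\mathcal V}$. The equation $Y\widehat R=1$ shows that $1\in\mathcal V$ and that $Y\mathcal V=\C$. Choose $w\in\mathcal V$ with $Yw=1$, and put $\mathcal V_0=\mathcal V\cap\ker Y$. Then $\widehat R-w-\bar w\in\mathcal V_0\otimes\overline{\mathcal V_0}$. Write $\mathcal V_0=\C\oplus\mathcal V_1$, absorb into $w$ the terms which involve $1$, and diagonalize the remaining form on $\mathcal V_1$. This gives \eqref{herm}.

Write \eqref{herm} as $\sum u_iv_i$, with $u=(1,w,f_1,\dots,f_d)$. The $v_i\in\overline\F$ are linearly independent over $\C$, so one of their generalized Wronskians is nonzero. By \eqref{Rhat}, the restriction to $\MM$ of $\partial_\zeta^\beta\widehat R=\sum u_i\,\partial_\zeta^\beta v_i$ lies in $\OO_\MM[1/h]$ for every $\beta$. Let $\pi$ be a prime of $\OO$ which does not divide $h$ in $\OO_\MM$. By Lemma~\ref{primes}, the nonzero elements of $\overline\F$ are units at $\pi$. By Cramer's rule, the $u_i$ have no pole along $\pi$. \qed

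\section{Normal form at the fixed point}

Write $w=G/D$ and $f_i=G_i/D$. Since $\widehat R\in\rho\B$,
\begin{equation}\label{div}
\rho\ \text{ divides }\ G\bar D+D\bar G+\sum\epsilon_iG_i\bar G_i\ \text{ in }\C[[Z,\zeta]].
\end{equation}
For $b\in\C^d$, put $w_b=w+\sum\epsilon_i\bar b_if_i$. The relations \eqref{herm} are preserved if we replace $f$ by $f-b$ and $w$ by $w_b-\frac12\sum\epsilon_i|b_i|^2$. We call this {\it recentering at} $b$.

\subsection{The poles of $w$ and $f$}
Call $b\in\C^d$ {\it attained} if there is an arc $\gamma$ such that $D\circ\gamma\neq0$, $f\circ\gamma=b$, and $w\circ\gamma$ has a pole.

\begin{lemma}\label{arcs}
The attained points affinely span $\C^d$.
\end{lemma}

\proof
By Borel's lemma, we represent formal series by smooth functions. Let $a\in M_1$ and $a_t=T_t(a)$. By Lemma~\ref{rate}, an identity between formal series holds at $a_t$ up to $O(t^{-\infty})$. Since $D$ divides a power of $h$ on $\MM$, the same lemma gives $|D(a_t)|\gtrsim t^{-N}$. So we may integrate $Yf_i=0$ and $Yw=1$ along the orbit. We find $b=b(a)\in\C^d$ such that
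\[
f(a_t)=b+O(t^{-\infty}),\qquad w(a_t)=it+O(1),
\]
locally uniformly in $a\in M_1$.

Let $I\subset\C[[Z,s]]$ be the ideal generated by $sG-D$ and the $G_i-b_iD$. These generators are $O(t^{-\infty})$ at the points $(a_t,1/w(a_t))$, which tend to the origin at a polynomial rate. Hence no power of $D$ lies in $I$. The curve selection lemma gives an arc $(\gamma,s)$ with $D\circ\gamma\neq0$, $f\circ\gamma=b$ and $1/(w\circ\gamma)=s$. So $b(a)$ is attained.

Suppose that all the $b(a)$ satisfy a nontrivial relation $\sum\lambda_ib_i=\lambda_0$. The series $g=\sum\lambda_iG_i-\lambda_0D$ is nonzero, because $1,f_1,\dots,f_d$ are independent. But $g\circ T_t=O(t^{-\infty})$ on a neighborhood of a point $a$ in $M_1$. By Lemma~\ref{rate}, the image of this neighborhood contains the ball of $M$ of center $a_t$ and radius $t^{-N}$, for some $N$ and all large $t$. Since $g|_M$ has finite order $k$ at $p$, its supremum on this ball is $\gtrsim t^{-Nk}$. This is a contradiction.
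\endproof

\begin{lemma}\label{pole}
If $b$ is attained, then $1/w_b$ is the product of a unit of $\OO$ and a positive power of $Z_0$.
\end{lemma}

\proof
Let $\gamma$ be a corresponding arc, and put $s=1/(w\circ\gamma)$. This series has some order $e\geq1$. The series $\rho_\gamma=\rho(Z,\bar\gamma(\lambda))$ is prime in $\C[[Z,\lambda]]$, since it has a linear term in $Z_0$. Substitute $\zeta=\bar\gamma(\lambda)$ in \eqref{div} and cancel the nonzero factor $\bar G(\bar\gamma(\lambda))$. We find that
\begin{equation}\label{pencil}
\rho_\gamma\ \text{ divides }\ D+\bar s(\lambda)\,Dw_b.
\end{equation}
For $\lambda=0$, this says that $Z_0$ divides $D$. Hence $Z_0\circ\gamma\neq0$, so $\rho_\gamma(0,\lambda)$ has finite order $\ell\geq1$. By the Weierstrass theorem, the domain $\C[[Z,\lambda]]/(\rho_\gamma)$ is a free $\OO$-module of rank $\ell$. The norm of $\lambda$ is a unit multiple of $\rho_\gamma(Z,0)$, that is, of $Z_0$. By \eqref{pencil}, we have $1/w_b=-\bar s(\lambda)$ in the fraction field of this domain. Taking norms, we see that $w_b^{-\ell}$ is a unit multiple of $Z_0^e$. The lemma follows, as $\OO$ is factorial.
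\endproof

Take $d+1$ affinely independent attained points. The corresponding $w_b$ span the same space as $w,f_1,\dots,f_d$. Recenter at one of these points for which the pole order $j\geq1$ of $w_b$ is largest, and multiply the coordinate $Z_0$ by a suitable unit. Then
\[
w=Z_0^{-j},\qquad F_i:=f_i/w\in\OO.
\]
Moreover $F_i(0)=0$, because $f_i$ now vanishes on an arc. For some $u\in\C[[Z,\zeta]]$,
\begin{equation}\label{star}
(Z_0\zeta_0)^j\,\widehat R=Z_0^j+\zeta_0^j+\sum\epsilon_iF_i\bar F_i=\rho\,u.
\end{equation}
Applying $Y$ and restricting to $\MM$, we get
\begin{equation}\label{hu}
(Z_0\zeta_0)^j=h\,u\quad\text{in }\OO_\MM.
\end{equation}

\subsection{An Euler field}
{\it No nonconstant arc annihilates $Z_0,F_1,\dots,F_d$.} Indeed, for such an arc $\gamma$, \eqref{star} shows that $\rho(Z,\bar\gamma(\lambda))$ divides $Z_0^j$. It is then a unit multiple of $Z_0$, so $\rho(\gamma(\lambda'),\bar\gamma(\lambda))=0$. This contradicts finite type.

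It follows that the restrictions of the $F_i$ to $\{Z_0=0\}$ define a finite map, which has generic rank $n-1$. So some $n\times n$ minor of the Jacobian matrix of $(Z_0,F)$ is not divisible by $Z_0$.

Consider the field $X=-wY=-Z_0^{-j}Y$. By \eqref{herm},
\[
XZ_0=Z_0/j,\qquad XF_i=F_i.
\]
Its only possible pole is along $\{Z_0=0\}$. Cramer's rule, applied with the above minor, excludes this pole. So $X$ has coefficients in $\OO$.

Hence $Z_0^j$ divides $h=Y\rho$ in $\OO_\MM$. By \eqref{hh}, so does $\zeta_0^j$. By Lemma~\ref{primes}, their product divides $h$, and \eqref{hu} shows that $u$ is a unit. The middle member of \eqref{star} must then have a nonzero linear part. Since $F_i(0)=0$, we conclude that
\[
j=1.
\]

The field $X$ vanishes at the origin, for otherwise its integral curve would be a nonconstant arc annihilating $Z_0$ and the $F_i$. In the formal Jordan decomposition of $X$, the nilpotent part kills the eigenfunctions $Z_0$ and $F_i$. These have generic rank $n$, so the nilpotent part is zero. We may thus complete $Z_0$ to formal coordinates in which
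\[
X=Z_0\,\partial_{Z_0}+\sum_{k\geq1}a_kZ_k\,\partial_{Z_k}.
\]
Some $F_i$ is nonzero on the $Z_k$-axis, so it contains a monomial $Z_k^{m_k}$. This gives $a_k=1/m_k$. Consequently
\[
F_i=b_iZ_0+P_i(Z'),
\]
where $b_i\in\C$ and $P_i$ is a combination of monomials $Z'^\alpha$ with ${\rm wt}\,\alpha=1$.

\subsection{End of the proof of Theorem~\ref{tech}}
We recenter at $b=(b_1,\dots,b_d)$. Then $f_i=P_i(Z')/Z_0$ and $w=v/Z_0$, where $v\in\OO$ and $v(0)=1$. Take $Z_0/v$ and the $Z_k/v^{1/m_k}$ as new coordinates. This leaves unchanged the functions $P_i(Z')/Z_0$ and the first integrals $Z_k^{m_k}/Z_0$ of $Y$, and it gives $w=1/Z_0$. Hence $Y=Y_0$. With $P=\sum\epsilon_i|P_i|^2$, the relations \eqref{star} and \eqref{hu} become
\[
Z_0+\bar Z_0+P(Z')=\rho\,u,\qquad |Z_0|^2=hu\ \text{ on }\MM,
\]
where $u$ is a real unit. We evaluate the second one along an orbit in $M_1$, where $h\gtrsim t^{-N}$. This shows that $u(0)>0$.

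It remains to check that $P$ is admissible. Truncate the coordinates at a high order, and dilate them by $(Z_0,Z_k)\mapsto(sZ_0,s^{1/(2m_k)}Z_k)$ with $s\to0$. The suitably normalized defining functions of $\Omega$ converge in $\mathcal C^2$ to $2\,\Re Z_0+P(Z')$. So the limit hypersurface is pseudoconvex, which means that $P$ is plurisubharmonic.

Let $Z'\neq0$ and $m'=m_1\cdots m_{n-1}$. On the curve $\lambda\mapsto(\lambda^{m'/m_k}Z_k)_{k\geq1}$, the function $P$ equals $|\lambda|^{2m'}P(Z')$. It is subharmonic there, so $P(Z')\geq0$. If $P(Z')$ were zero, this curve, placed in $\{Z_0=0\}$, would be a nonconstant formal curve in $M$. Hence $P(Z')>0$. This proves Theorem~\ref{tech}, and with it Theorem~\ref{main}. \qed

\end{document}
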